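\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Product Sets and Character Sums to Composite Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $A$ be a finite set of non-zero real numbers for which
$|A+A|\le K|A|$. A theorem of Elekes and Ruzsa \cite{ER} then gives
\begin{equation}\label{er}
|AA|\gg_K |A|^2/\log(2|A|).
\end{equation}
In the ring $\Z_q=\Z/q\Z$ such a bound can fail, either because $A$ is
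too large, or because it occupies too few residue classes modulo some
divisor of $q$. Our first aim is to show that, once these possibilities
are ruled out, (\ref{er}) holds for every modulus, with $q^{\ep}$ in place
of the logarithm. For $A\subseteq\Z_q$ and $d\mid q$ we write $A_d$ for
the image of $A$ in $\Z_d$. We let $E(A,B)$ be the number of solutions of
$ab=a'b'$ in which $a,a'\in A$ and $b,b'\in B$ are all units.

\begin{theorem}\label{t1}
Let $K\ge1$ and $\ep>0$, and let $q$ be any positive integer. Suppose
that $A,B\subseteq\Z_q$ are non-empty, with $|A+A|\le K|A|$ and
$|B+B|\le K|B|$. Then
\[E(A,B)\ll_{K,\ep}q^{\ep}|A|^2|B|^2Q^{-1}\]
in each of the two cases
\begin{enumerate}
\item[(i)] $Q=\Delta^{-2}q^{\sigma}$, where $0\le\sigma\le1$ and
$\Delta\ge1$ are such that $|A_d||B_d|\ge\Delta^{-1}d^{\sigma}$ for
every $d\mid q$; and
\item[(ii)] $q$ is square-free and
$Q=\min_{d\mid q}|A_d||B_d|\,q/d$.
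\end{enumerate}
\end{theorem}

When $A$ and $B$ consist of units, Cauchy's inequality yields
$|AB|\gg q^{-\ep}Q$. Thus if $|A|=q^{\alpha}$ with $\alpha\le1/2$, and
$|A_d|\gg d^{\alpha}$ for all $d\mid q$, we have
$|AA|\gg q^{-\ep}|A|^2$. Moreover it is trivial that
$|AB|\le|A_d||B_d|q/d$, so that for square-free $q$ the theorem
determines $|AB|$ to within a factor $q^{\ep}$, however the two sets are
distributed. The formula in (ii) does not extend to general moduli. If
$q=p^2$ and $A=B=\{1+pj:1\le j\le\sqrt p\}$ then the minimum has order
$p$, while $|AB|\le2\sqrt p$.

For general $q$ the fundamental earlier result is Bourgain's sum-product
theorem \cite{Bour}. Under a non-concentration hypothesis this gives
$|A+A|+|AA|\ge|A|^{1+c}$ for some small $c>0$. Garaev \cite{Gar} has
explicit bounds for large sets. These results apply to arbitrary sets,
whereas we keep $K$ fixed, and in return obtain the optimal exponent.

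Much more is known when $q$ is prime. Following work of Kerr
\cite{Kerr}, Alsetri and Shao \cite{AS} found the expected bound for
$E(A,A)$ for generalized arithmetic progressions of rank 2, and
conjectured it for every rank. Lewko \cite{Lew}, and Miao and Xie
\cite{MX}, have since proved the Szemer\'edi--Trotter theorem over prime
fields, and the prime case of Theorem \ref{t1} follows from this by the
argument of Elekes and Ruzsa. For high powers of a fixed prime the
problem belongs to the $p$-adic theory of projections, for which see Shen
\cite{Shen}. We claim no novelty in these two cases. However the
polynomial method needs a field, and it does not seem possible to treat
the prime factors of $q$ one at a time, since a sparse set in $\Z_q$ may
cover every class modulo each of them. Our proof uses no incidence
theorem.

Our second aim is to extend the estimates of Burgess \cite{B1}, \cite{B2}
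from intervals to progressions of any rank. By a convex body we shall
mean a compact convex set with non-empty interior, symmetric about the
origin.

\begin{theorem}\label{t2}
Let $\chi$ be a primitive character to a square-free modulus $q>1$, and
let $\ep>0$. Let $\cC\subset\R^k$ be a convex body and $\phi$ a linear
form with integer coefficients. Suppose that $\phi(\cC\cap\Z^k)$ meets at
least $q^{1/4+\ep}$ residue classes modulo $q$. Then
\[\sum_{\x\in\cD\cap\Z^k}\chi(c+\phi(\x))e(\xi\cdot\x)
\ll_{k,\ep}|\cC\cap\Z^k|\,q^{-\ep^2/(150k)}\]
uniformly for $c\in\Z$, for $\xi\in\R^k$, and for convex sets
$\cD\subseteq\cC$.
\end{theorem}

This covers both generalized arithmetic progressions and Bohr sets, and
the exponent $1/4$ is the same as for an interval. Nothing is assumed
about the proper divisors of $q$. A statement of this kind is false for
$q=p^2$. In that case $\chi(1+pax)=e(x/p)$ for a suitable $a$, and there
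is no cancellation over the range $|x|\le p/6$.

For composite moduli Shao \cite{Shao} has an analogue of the
P\'olya--Vinogradov inequality, which is non-trivial for proper
progressions of size $q^{1/2+\ep}$. For prime moduli Chang \cite{Chang}
reached the exponent $2/5$, and this was lowered to $1/3$ by Volostnov
\cite{Vol} and by Schoen and Shkredov \cite{SS}. Bohr sets were treated
by Hanson \cite{Han}. Still for prime moduli, Alsetri and Shao \cite{AS}
obtained $1/4$ in rank 2, and with the incidence theorem just mentioned
their deduction extends to any rank. We are not aware of an earlier
result with exponent $1/4$ for composite moduli, even in rank 2.

There is also a consequence for double sums. Let $\chi$ be as in Theorem
\ref{t2}, and suppose that $A\subseteq\Z_q$ has $|A+A|\le K|A|$ and
$|A|\ge q^{1/4+\ep}$. Then there is a $\delta=\delta(K,\ep)>0$ such that
\begin{equation}\label{double}
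\sum_{a,b\in A}\alpha_a\alpha'_b\,\chi(a+b)\ll_{K,\ep}|A|^2q^{-\delta}
\end{equation}
for any coefficients $\alpha_a,\alpha'_b$ of modulus at most 1.

Both theorems come down to counting solutions of a congruence. As in
Konyagin \cite{Kon} and Heath-Brown \cite[\S4]{HB}, we regard these as
points in a family of lattices, and use the fact that a lattice in the
family is largely determined by its short vectors. This principle, and
its dual, suffice when the region is very small or very large. The new
step, in \S2, is to interpolate between the two extremes, by convexity
under dilation and induction on the rank. It leads to the following
estimate. We derive Theorem \ref{t2} from this estimate in \S3, prove the
estimate in \S4, and deduce Theorem \ref{t1} and (\ref{double}) in \S5.

\begin{lemma}\label{key}
For $i=1,2$ let $\cC_i\subset\R^k$ be a convex body, $\phi_i$ a linear
form with integer coefficients, and $c_i$ an integer. Let $\cN(d)$ be the
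number of integer points $(\x_1,\x_2)\in\cC_1\times\cC_2$ for which $d$
divides both $\phi_1(\x_1)$ and $\phi_2(\x_2)$. For each unit $z\in\Z_q$
let $\rho(z)$ be the number of integer points of $\cC_1\times\cC_2$ with
\[c_1+\phi_1(\x_1)\equiv z\{c_2+\phi_2(\x_2)\}\pmod q,\qquad
\gcd(c_2+\phi_2(\x_2),q)=1,\]
and put $\cE:=\sum_z\rho(z)^2$. Then for $0\le\sigma\le1$ and $\ep>0$ we
have
\begin{equation}\label{k1}
\cE\ll_{k,\ep}q^{\ep-\sigma}\max_{d\mid q}\{\cN(d)d^{\sigma}\}^2.
\end{equation}
If $q$ is square-free we also have
\begin{equation}\label{k2}
\cE\ll_{k,\ep}q^{\ep}\cN(1)\max_{d\mid q}\{\cN(d)d/q\}.
\end{equation}
\end{lemma}

Implied constants may always depend on the dimension $k$. We write
$\tau(q)$ for the divisor function, and $q^{o(1)}$ for a factor which is
$O_{\ep'}(q^{\ep'})$ for every $\ep'>0$. Any fixed power of
$\tau(q)\log 2q$ is such a factor.

\section{Preliminary Bounds for Lattices}

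A convex body $\cC\subset\R^k$ can be covered by $O(\eta^{-k})$
translates of $\eta\cC$, for $0<\eta\le1$, and two points in a translate
of $\frac12\cC$ differ by a point of $\cC$. Hence for any discrete
subgroup $\Gamma$ of $\R^k$, any $\x\in\R^k$ and any $R\ge1$ we have
\begin{equation}\label{cover}
|(\x+\Gamma)\cap R\cC|\ll R^k|\Gamma\cap\cC|.
\end{equation}
Given an integral linear form $\phi$ we write
\[N(d):=\#\{\x\in\cC\cap\Z^k:\,d\mid\phi(\x)\}.\]
A residue class modulo $d$ which is attained by $\phi$ on $\cC\cap\Z^k$
is attained $O(N(d))$ times there, and at least $N(d)$ times on
$2\cC\cap\Z^k$. Thus
\begin{equation}\label{classes}
\#\{\phi(\x)\bmod d:\,\x\in\cC\cap\Z^k\}\asymp N(1)/N(d).
\end{equation}

We shall need to form quotients of lattices, and so we allow torsion. By
a \emph{Euclidean group} we mean a finitely generated abelian group
$\Lambda$ with a Euclidean norm on $\Lambda\otimes\R$. For $x\in\Lambda$
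we write $|x|$ for the norm of its image. If $T$ is the torsion subgroup
we define
\[\deg\Lambda:=\log|T|-\log\det(\Lambda/T),\]
a lattice of rank zero having determinant 1. Thus $\exp(\deg\Lambda)$ is
the number of elements of $\Lambda$ per unit volume. A subgroup $\Gamma$
inherits a norm, and so does $\Lambda/\Gamma$, by orthogonal projection.
We then have $\deg\Lambda=\deg\Gamma+\deg(\Lambda/\Gamma)$. For any two
subgroups the isomorphism
$\Gamma'/(\Gamma\cap\Gamma')\to(\Gamma+\Gamma')/\Gamma$ does not increase
norms, whence
\begin{equation}\label{super}
\deg\Gamma+\deg\Gamma'\le\deg(\Gamma\cap\Gamma')+\deg(\Gamma+\Gamma').
\end{equation}
This inequality, and the device of splitting a lattice along an extremal
subgroup, come from the reduction theory of Stuhler \cite{Stu} and
Grayson \cite{Gra}.

Only finitely many subgroups have degree exceeding a given bound, and we
set
\[h(\Lambda):=\max_{\Gamma\subseteq\Lambda}\deg\Gamma,\qquad
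\theta(\Lambda):=\sum_{x\in\Lambda}\exp(-\pi|x|^2).\]
Then
\begin{equation}\label{same}
\exp h(\Lambda)\asymp\#\{x\in\Lambda:\,|x|\le1\}\asymp\theta(\Lambda),
\end{equation}
with constants depending only on the rank. To check this we may factor
out $T$, which divides all three quantities by $|T|$. If
$\mu_1\le\mu_2\le\ldots$ are the successive minima, the middle term has
order $\prod\max(1,\mu_i^{-1})$, see \cite[\S3.5]{TV}. By Minkowski's
second theorem the least determinant of a subgroup of rank $j$ has order
$\mu_1\cdots\mu_j$. This gives the first relation, and the second follows
from (\ref{cover}). As in Banaszczyk \cite{Ban}, the advantage of the
Gaussian weight is that
\begin{equation}\label{pos}
\sum_{x\in\Lambda}\omega(x)\exp(-\pi|x|^2)\ge0
\end{equation}
for every character $\omega$ of $\Lambda$. The sum vanishes if $\omega$
is non-trivial on $T$, and otherwise one applies Poisson summation.

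We can now state the mean-value estimate on which the paper depends.

\begin{lemma}\label{mean}
Let $s$ be a positive integer, let $0<\lambda\le1\le\kappa$, and let
$\beta$ be a completely multiplicative function with
$p^{\lambda}\le\beta(p)\le p$ for all primes $p$. Let $w$ be a random
element of $\Z_s$ such that, for each $d\mid s$, every residue class
modulo $d$ has probability at most $\kappa/\beta(d)$.

Suppose that $\Lambda$ is a Euclidean group of rank at most $k$, and that
$\psi_1,\psi_2$ are homomorphisms from $\Lambda$ to a cyclic group $G$
whose order divides $s$. For each subgroup $\Gamma\subseteq\Lambda$ let
$n(\Gamma)$ be the order of $\psi_1(\Gamma)+\psi_2(\Gamma)$, and put
\begin{align*}
u(\Gamma)&:=\deg\Gamma-\log\beta(n(\Gamma)),\\
v(\Gamma)&:=\deg\Gamma-2\log n(\Gamma)+\log\beta(n(\Gamma)).
\end{align*}
Let $U(\Lambda)$ and $V(\Lambda)$ be the maxima of $u$ and $v$ over all
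subgroups, and let
$\Lambda_w:=\{x\in\Lambda:\psi_1(x)=w\psi_2(x)\}$. Then
\[2\,\Ex\,h(\Lambda_w)\le U(\Lambda)+V(\Lambda)
+C_k\lambda^{-1}\log(2\kappa\tau(s)),\]
where $C_k$ depends only on $k$.
\end{lemma}

For the proof we write $\cL:=\lambda^{-1}\log(2\kappa\tau(s))$ and
\[D(\Lambda):=2\,\Ex\,h(\Lambda_w)-U(\Lambda)-V(\Lambda).\]
Note that
\begin{equation}\label{diff}
u(\Gamma)-v(\Gamma)=2\log\{n(\Gamma)/\beta(n(\Gamma))\}
\end{equation}
is non-negative, and does not decrease when $\Gamma$ is enlarged. Since
$u$ and $v$ vanish on the zero subgroup we have
$U(\Lambda)\ge V(\Lambda)\ge0$.

We begin by showing that $D(\Lambda)\le c_k\cL$, for a suitable constant
$c_k$, in each of the three cases
\begin{enumerate}
\item[(a)] $U(\Lambda)=0$;
\item[(b)] $V(\Lambda)=v(\Lambda)$; or
\item[(c)] $\Lambda$ has rank zero.
\end{enumerate}
We may assume here that $G=\Z_n$ with $n=n(\Lambda)$. For $d\mid n$ let
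$\Lambda[d]$ be the subgroup on which $\psi_1$ and $\psi_2$ both vanish
modulo $d$. Any subgroup $\Gamma$ of $\Lambda[d]$ has
$n(\Gamma)\mid n/d$, so that (\ref{same}) yields
\begin{equation}\label{UV}
\theta(\Lambda[d])\ll\beta(n/d)\exp U(\Lambda),\qquad
\theta(\Lambda[d])\ll\frac{(n/d)^2}{\beta(n/d)}\exp V(\Lambda).
\end{equation}
Moreover $\Ex\,h(\Lambda_w)\le\log\Ex\,\theta(\Lambda_w)+O(1)$, by
(\ref{same}) and Jensen's inequality.

If $\gcd(\psi_2(x),n)=d$ then the equation $\psi_1(x)=w\psi_2(x)$ forces
$x$ to lie in $\Lambda[d]$, and determines $w$ modulo $n/d$. Hence
\[\Ex\,\theta(\Lambda_w)\le
\kappa\sum_{d\mid n}\frac{\theta(\Lambda[d])}{\beta(n/d)}
\ll\kappa\tau(s)\exp U(\Lambda),\]
which settles case (a).

For case (b) we put
\[F(a,b):=\sum_{x\in\Lambda}
e\left(\frac{a\psi_1(x)+b\psi_2(x)}{n}\right)\exp(-\pi|x|^2),\]
so that $F(a,b)\ge0$ by (\ref{pos}), and
$\theta(\Lambda_w)=n^{-1}\sum_{a\in\Z_n}F(a,-aw)$. If $a$ has additive
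order $d$ then $-aw$ lies in the subgroup of order $d$, and takes any one
value with probability at most $\kappa/\beta(d)$. The sum of $F(a,b)$
over all $a,b$ in this subgroup is $d^2\theta(\Lambda[d])$. It follows
from (\ref{UV}) that
\[\Ex\,\theta(\Lambda_w)\le
\frac{\kappa}{n}\sum_{d\mid n}\frac{d^2\theta(\Lambda[d])}{\beta(d)}
\ll\kappa\tau(s)\frac{n}{\beta(n)}\exp V(\Lambda).\]
By (\ref{diff}) this gives
\[2\,\Ex\,h(\Lambda_w)\le2V(\Lambda)+u(\Lambda)-v(\Lambda)+O(\cL),\]
which is enough when $V(\Lambda)=v(\Lambda)$.

In case (c) the group $\Lambda$ is finite. If $g(w)$ is the index in
$\Z_n$ of the image of $\psi_1-w\psi_2$ then
$|\Lambda_w|=|\Lambda|g(w)/n$, so that
\[2h(\Lambda_w)=u(\Lambda)+v(\Lambda)+2\log g(w).\]
When $g(w)=g$ we have $\psi_1\equiv w\psi_2\pmod g$ identically. Since
the values of $\psi_1$ and $\psi_2$ generate $\Z_n$, the map $\psi_2$ is
then surjective modulo $g$, and $w$ is determined modulo $g$. Thus
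$\Ex\,g(w)^{\lambda}\le\Ex\,\beta(g(w))\le\kappa\tau(s)$, whence
$\Ex\log g(w)\le\cL$, as required.

Next we split $\Lambda$ along a subgroup $\Gamma$. The maps $\psi_i$
restrict to $\Gamma$, and induce maps from $\Lambda/\Gamma$ to the cyclic
group $G/(\psi_1(\Gamma)+\psi_2(\Gamma))$. All our notation therefore
applies to $\Gamma$ and to $\Lambda/\Gamma$, with the same $w$. Since
$\beta$ is completely multiplicative we have
\begin{equation}\label{quot}
u(\Gamma'/\Gamma)=u(\Gamma')-u(\Gamma),\qquad
v(\Gamma'/\Gamma)=v(\Gamma')-v(\Gamma)
\end{equation}
whenever $\Gamma\subseteq\Gamma'$. If instead $\Gamma'$ is any subgroup
of $\Lambda_w$ then $\Gamma\cap\Gamma'\subseteq\Gamma_w$ and
$(\Gamma+\Gamma')/\Gamma\subseteq(\Lambda/\Gamma)_w$, so that
(\ref{super}) produces
\begin{equation}\label{split}
h(\Lambda_w)\le h(\Gamma_w)+h((\Lambda/\Gamma)_w).
\end{equation}

Suppose that $u(\Gamma)=U(\Lambda)$. Then $U(\Gamma)=U(\Lambda)$ and
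$V(\Gamma)\le V(\Lambda)$, while (\ref{quot}) shows that
$U(\Lambda/\Gamma)=0$, and hence that $V(\Lambda/\Gamma)=0$. By
(\ref{split}) we have $D(\Lambda)\le D(\Gamma)+D(\Lambda/\Gamma)$, and
case (a) applies to $\Lambda/\Gamma$. Thus
\begin{equation}\label{su}
D(\Lambda)\le D(\Gamma)+c_k\cL\qquad\mbox{if }u(\Gamma)=U(\Lambda).
\end{equation}
Suppose on the other hand that $v(\Gamma)=V(\Lambda)$. Then
$V(\Gamma)=v(\Gamma)$ and $V(\Lambda/\Gamma)=0$. The monotonicity of
(\ref{diff}) shows that $U(\Gamma)=u(\Gamma)$, and (\ref{quot}) gives
$U(\Lambda/\Gamma)\le U(\Lambda)-u(\Gamma)$. Again we have
$D(\Lambda)\le D(\Gamma)+D(\Lambda/\Gamma)$, and this time case (b)
applies to $\Gamma$. Thus
\begin{equation}\label{sv}
D(\Lambda)\le D(\Lambda/\Gamma)+c_k\cL\qquad\mbox{if }v(\Gamma)=V(\Lambda).
\end{equation}

We now argue by induction on $k$, starting from case (c). Call $\Lambda$
\emph{balanced} if $V(\Lambda)=0$ and $U(\Lambda)=u(\Lambda)$. By
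(\ref{sv}) we may pass to a quotient with $V=0$, and by (\ref{su}) we may
then pass to a balanced subgroup of it. At a cost of $2c_k\cL$ we may
therefore suppose that $\Lambda$ is balanced, and by the inductive
hypothesis that its rank is exactly $k\ge1$.

Let $\Lambda^t$ denote $\Lambda$ with its norm multiplied by $\exp(-t)$.
This change adds $t\rk\Gamma$ to each of $\deg\Gamma$, $u(\Gamma)$ and
$v(\Gamma)$. Put
\[t_+:=\min_{\rk\Gamma>0}\frac{-v(\Gamma)}{\rk\Gamma},\qquad
t_-:=-\min_{\rk\Gamma<k}\frac{u(\Lambda)-u(\Gamma)}{k-\rk\Gamma}.\]
Both minima are attained, since $v(\Gamma)\le u(\Gamma)\le\deg\Gamma$. We
have $t_-\le0\le t_+$, and $\Lambda^t$ is balanced for
$t_-\le t\le t_+$. On this range
\[U(\Lambda^t)+V(\Lambda^t)=u(\Lambda)+kt\]
is linear in $t$. However $h((\Lambda^t)_w)$ is a maximum of linear
functions of $t$. Hence $D(\Lambda^t)$ is convex on $[t_-,t_+]$, and
\[D(\Lambda)\le\max\{D(\Lambda^{t_-}),D(\Lambda^{t_+})\}.\]
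When $t=t_-$ the maximum of $u$ is attained by a subgroup of rank less
than $k$, and we apply (\ref{su}). When $t=t_+$ the maximum of $v$ is
attained by a subgroup of positive rank, and we apply (\ref{sv}). In
either case we reach a group of rank at most $k-1$. Lemma \ref{mean}
therefore holds with $C_k=C_{k-1}+3c_k$.

\section{Burgess's method for progressions}

Here we assume (\ref{k2}) and prove Theorem \ref{t2}. Implied constants
may depend on $\ep$. We may suppose that $\ep<1$ and that $q$ is large.
Let $S$ be the sum to be estimated, write $X:=\cC\cap\Z^k$, and set
\[r:=\lceil12(k+1)/\ep\rceil,\qquad\eta:=q^{-1/r},\qquad
H:=\lceil q^{1/(2r)}\rceil.\]

The first task is to decide which factor of $q$ is to supply the
cancellation. With $N(d)$ as in \S2 we put
\[W:=\max_{d\mid q}N(d)d^{1/4},\]
and suppose that the maximum occurs at $d=d_0$. By (\ref{classes}) the
hypothesis of the theorem gives
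$N(q)\ll N(1)q^{-1/4-\ep}\le Wq^{-1/4-\ep}$. Thus for $s\mid q$ we have
both
\[N(q/s)\le Wq^{-1/4}s^{1/4}\quad\mbox{and}\quad
N(q/s)\ll sN(q)\ll Wq^{-1/4-\ep}s.\]
Combining these with weights $2/3$ and $1/3$ we find that
\begin{equation}\label{Ns}
N(q/s)\ll Wq^{-1/4-\ep/3}s^{1/2}.
\end{equation}

We cover $\cC$ by $O(\eta^{-k})$ translates of $\frac12\eta\cC$, and
$\R/\Z$ by $O(\eta^{-1})$ arcs of length $\eta$. Applying the box
principle to the points counted by $N(d_0)$, and taking differences, we
obtain $\gg\eta^{k+1}N(d_0)$ integer vectors $\y\in\eta\cC$ with
$d_0\mid\phi(\y)$ and $\|\xi\cdot\y\|\le\eta$. Let $d_1$ be the most
frequent value of $\gcd(\phi(\y),q)$ among these, and let $\cY$ be the
corresponding set of vectors. Since $d_1\ge d_0$ and
$\eta^{-k-1}\le q^{\ep/12}$ we have
\begin{equation}\label{W}
W\ll q^{\ep/12+o(1)}|\cY|d_1^{1/4}.
\end{equation}
Put $m:=q/d_1$. As $q$ is square-free we may write $\chi=\chi_1\chi_2$,
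with primitive characters to moduli $d_1$ and $m$ respectively, and
$\phi(\y)$ is coprime to $m$ for each $\y\in\cY$.

We now replace $\x$ by $\x+j\y$ in the summand of $S$, where $\y\in\cY$
and $1\le j\le H$. For $\y\ne\mathbf0$, any coset of $\Z\y$ which meets
$X$ has at least $\eta^{-1}$ points in $2\cC$. By (\ref{cover}) there are
therefore $O(\eta|X|)$ such cosets, and each meets $\cD$ in a string of
consecutive points. The shift thus alters $S$ by $O(H\eta|X|)$, and the
factor $e(j\xi\cdot\y)$ may be removed with an error of the same order.
We also have
\[\chi(c+\phi(\x+j\y))=\chi_1(c+\phi(\x))\chi_2(\phi(\y))\chi_2(z+j),\]
where $z$ is defined by
\begin{equation}\label{z}
c+\phi(\x)\equiv z\phi(\y)\pmod m.
\end{equation}
Let $\nu(z)$ be the number of $(\x,\y)\in X\times\cY$ satisfying
(\ref{z}). Averaging over $\y$ and $j$ we obtain
\begin{equation}\label{shift}
S\ll\frac{1}{H|\cY|}\sum_{z\in\Z_m}\nu(z)
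\Bigl|\sum_{j=1}^H\chi_2(z+j)\Bigr|+|X|q^{-1/(2r)}.
\end{equation}

To bound $\sum\nu(z)^2$ we divide $X$ according to the class of
$\phi(\x)$ modulo $d_1$. By (\ref{classes}) there are $O(|X|/N(d_1))$
parts. Fix one of them, containing a point $\x_0$ say, and let $\nu_0(z)$
be its contribution to $\nu(z)$. By inclusion-exclusion, any $\tau(m)^2$
consecutive integers include one coprime to $m$. For each $z$ we may
therefore choose an integer $0\le i<\tau(m)^2$ so that $z+i$ is a unit
modulo $m$. For large $q$ the point $\x':=\x-\x_0+i\y$ lies in $3\cC$,
and in the lattice on which $d_1\mid\phi$. Moreover
\[c+\phi(\x_0)+\phi(\x')\equiv(z+i)\phi(\y)\pmod m.\]
We identify this lattice with $\Z^k$ and apply Lemma \ref{key} to the
modulus $m$, with both bodies equal to $3\cC$. Then
$\nu_0(z)\le\rho(z+i)$, and (\ref{cover}) gives $\cN(d)\ll N(d_1d)^2$ for
$d\mid m$. It follows from (\ref{k2}) and (\ref{Ns}) that
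\begin{align*}
\sum_z\nu_0(z)^2&\ll q^{o(1)}N(d_1)^2\max_{s\mid m}N(q/s)^2s^{-1}\\
&\ll N(d_1)^2W^2q^{-1/2-2\ep/3+o(1)}.
\end{align*}
We add up the parts by Minkowski's inequality and use (\ref{W}), whence
\begin{equation}\label{nu}
\Bigl\{\sum_z\nu(z)^2\Bigr\}^{1/2}\ll|X|Wq^{-1/4-\ep/3+o(1)}
\ll|X||\cY|m^{-1/4}q^{-\ep/5}.
\end{equation}

Finally we need Burgess's mean-value estimate \cite{B1}, \cite{B2}, in
the form recorded by Heath-Brown \cite[Lemma 2]{HB}. For a primitive
character $\chi_2$ to a cube-free modulus $m$, and any positive integers
$r$ and $H$, this states that
\[\sum_{z\in\Z_m}\Bigl|\sum_{j=1}^H\chi_2(z+j)\Bigr|^{2r}
\ll_r m^{o(1)}(mH^r+m^{1/2}H^{2r}).\]
(The case $m=1$ is trivial.) For our $H$ the second term dominates.
Since $\sum\nu(z)=|X||\cY|$, H\"older's inequality shows that the sum
over $z$ in (\ref{shift}) is
\[\ll(|X||\cY|)^{1-1/r}\Bigl\{\sum_z\nu(z)^2\Bigr\}^{1/(2r)}
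m^{1/(4r)}Hq^{o(1)}.\]
By (\ref{nu}) we conclude that $S\ll|X|q^{-\ep/(5r)+o(1)}$. Theorem
\ref{t2} follows, since $r\le25k/\ep$.

\section{Estimating $\cE$}

We turn to the proof of Lemma \ref{key}. We shall show that
\begin{equation}\label{gen}
\cE\ll_{\ep}q^{\ep}M^2\gamma(q)^{-1},\qquad
M:=\max_{d\mid q}\cN(d)\gamma(d),
\end{equation}
uniformly for completely multiplicative functions $\gamma$ with
$1\le\gamma(p)\le p$. The choice $\gamma(d)=d^{\sigma}$ then gives
(\ref{k1}).

Fix a positive integer $J$, on which implied constants may depend. It
suffices to prove that
\begin{equation}\label{genJ}
\cE\ll q^{1/J+o(1)}M^2\gamma(q)^{-1}
\end{equation}
when $\gamma(p)\ge p^{1/J}$ for all $p$. Indeed, replacing $\gamma(p)$ by
$\max(\gamma(p),p^{1/J})$ does not decrease $\gamma(q)$, and multiplies
$M$ by at most $q^{1/J}$, so that (\ref{gen}) will follow on taking
$J>3/\ep$.

By John's theorem there is a Euclidean norm on $\R^{2k}$ whose unit ball
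lies between two constant multiples of $\cC_1\times\cC_2$. We use it to
make $\Z^{2k}$ a Euclidean group. By (\ref{cover}) and (\ref{same}) any
subgroup $\Gamma$ then has $\asymp\exp h(\Gamma)$ points in
$\cC_1\times\cC_2$. When $df\mid q$ and $z$ is a unit modulo $d$ we let
$\Lambda(z,d,f)$ be the subgroup defined by
\[\phi_2(\x_2)\equiv0\pmod f,\qquad
\phi_1(\x_1)\equiv z\phi_2(\x_2)\pmod{df}.\]
This depends only on $z$ modulo $d$. We write $\cN(z,d,f)$ for the number
of its points in $\cC_1\times\cC_2$, and put
\[M(z,d):=\max_{f\mid q/d}\cN(z,d,f)\gamma(f).\]

We first record a bound valid for every unit $z$. Let $N_i(d)$ be the
counting function of \S2 for $\cC_i$ and $\phi_i$, so that
$\cN(d)=N_1(d)N_2(d)$. On $\Lambda(z,d,f)$ both $\phi_1(\x_1)$ and
$\phi_2(\x_2)$ are multiples of $f$, and each determines the other modulo
$df$. By (\ref{cover}) the count $\cN(z,d,f)$ is therefore both
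$O(N_1(df)N_2(f))$ and $O(N_1(f)N_2(df))$. Its square is thus
$O(\cN(f)\cN(df))$, and hence
\begin{equation}\label{start}
M(z,d)^2\ll M^2\gamma(d)^{-1}.
\end{equation}

Lemma \ref{mean} allows us to do better when $z$ may be chosen from a
well distributed set. Suppose that $ds\mid q$, and that $Y\subseteq\Z_{ds}$
is non-empty and lies in a single class $z_0$ modulo $d$. We say that $Y$
is \emph{$t$-spread over $z_0$} if, for every $s'\mid s$, each class
modulo $ds'$ contains at most $|Y|\gamma(s')^{-t}$ elements of $Y$.

\begin{lemma}\label{step}
Let $1/J\le t\le1$, and let $Y\subseteq\Z_{ds}$ be a set of units which
is $t$-spread over the class $z_0$ modulo $d$. Then there is a $z\in Y$
for which
\[M(z,ds)^2\ll q^{o(1)}M(z_0,d)^2\gamma(s)^{-1-t}.\]
\end{lemma}

For the proof we choose a subset $Y'\subseteq Y$, with
$|Y'|\ge|Y|/\tau(q)$, on which the maximum defining $M(z,ds)$ is attained
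at one and the same $f\mid q/(ds)$. We represent $z_0$ by an integer,
take $z$ uniformly at random in $Y'$, and write $z=z_0+dw$ with
$w\in\Z_s$. Then $w$ satisfies the hypothesis of Lemma \ref{mean} with
$\beta=\gamma^t$, $\lambda=J^{-2}$ and $\kappa=\tau(q)$.

We apply that lemma to $\Lambda=\Lambda(z_0,d,f)$, with the maps to
$\Z_s$ given by
\[\psi_1:=\frac{\phi_1(\x_1)-z_0\phi_2(\x_2)}{df},\qquad
\psi_2:=\frac{\phi_2(\x_2)}{f}.\]
Since $\phi_1-z\phi_2=df(\psi_1-w\psi_2)$ we have
$\Lambda_w=\Lambda(z,ds,f)$. If a subgroup $\Gamma$ has $n(\Gamma)=n$
then both maps vanish on it modulo $s/n$, so that
$\Gamma\subseteq\Lambda(z_0,d,fs/n)$. Writing
$P:=M(z_0,d)/\gamma(f)$ we therefore have
\[\deg\Gamma\le\log P-\log\gamma(s)+\log\gamma(n)+O(1).\]
Now $\gamma(n)^{1-t}\le\gamma(s)^{1-t}$ and $\gamma(n)^{1+t}\le n^2$,
whence
\begin{align*}
U(\Lambda)&\le\log P-t\log\gamma(s)+O(1),\\
V(\Lambda)&\le\log P-\log\gamma(s)+O(1).
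\end{align*}
Lemma \ref{mean} thus provides a $z\in Y'$ with
$\cN(z,ds,f)^2\ll q^{o(1)}P^2\gamma(s)^{-1-t}$, and Lemma \ref{step}
follows on multiplying by $\gamma(f)^2$.

An arbitrary set need not be spread at all. We shall break the modulus
into blocks on which it is spread with steadily increasing exponents.
Decompositions of this type are familiar in the theory of projections,
see Orponen and Shmerkin \cite{OS} for example.

\begin{lemma}\label{dec}
Let $n\mid q$, let $Z\subseteq\Z_n$ be non-empty, and let $t>0$. Then
there exist a divisor $d\mid n$, a non-empty set $Z'\subseteq\Z_d$, and a
number $R\ge1$, such that
\begin{enumerate}
\item[(i)] for each $z_0\in Z'$ there is a set $Y\subseteq Z$ with
$R\le|Y|<2R$ which is $t$-spread over $z_0$;
\item[(ii)] $|Z|\ll q^{o(1)}R|Z'|$; and
\item[(iii)] for $d'\mid d$, each class modulo $d'$ contains at most
$2\gamma(d/d')^t$ elements of $Z'$.
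\end{enumerate}
\end{lemma}

To see this, consider all divisors $d\mid n$ and all intersections $Y$ of
$Z$ with a residue class modulo $d$, and choose a pair for which
$|Y|\gamma(d)^t$ is maximal. Then $Y$ is $t$-spread over its class. We
remove $Y$ and repeat the process with what remains, until $Z$ is
exhausted. We now keep only those pieces having a certain modulus $d$,
and size in a certain dyadic range $[R,2R)$, chosen so that they contain
$\gg|Z|/(\tau(q)\log2q)$ elements in total. They lie in distinct classes
modulo $d$, and we let $Z'$ be the set of these classes. This gives (i)
and (ii). Suppose that $\ell\ge1$ of the pieces we have kept lie in one
class modulo $d'$. When the first of them was chosen, that class still
contained at least $\ell R$ elements. By maximality
$\ell R\gamma(d')^t\le2R\gamma(d)^t$, which gives (iii).

We can now prove (\ref{genJ}). Let $T\ge1$, and let $Z$ be a non-empty
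set of units modulo $q$ on which $\rho(z)\ge T$. We put $d_{J+1}=q$ and
$Z^{(J+1)}=Z$. For $j=J,J-1,\ldots,1$ in turn we apply Lemma \ref{dec} to
$Z^{(j+1)}$ with $t=j/J$, obtaining a divisor $d_j\mid d_{j+1}$, a set of
units $Z^{(j)}\subseteq\Z_{d_j}$, and a number $R_j$. Write
$s_j:=d_{j+1}/d_j$. Part (iii) shows that
\[|Z^{(1)}|\le2\gamma(d_1)^{1/J}\quad\mbox{and}\quad
R_j\le2\gamma(s_j)^{(j+1)/J},\quad(1\le j<J),\]
so that part (ii) yields
\begin{equation}\label{Z}
|Z|\ll q^{o(1)}R_J\,\gamma(d_1)^{1/J}
\prod_{j=1}^{J-1}\gamma(s_j)^{(j+1)/J}.
\end{equation}

We next work in the opposite direction. Starting from any
$z_1\in Z^{(1)}$ we use part (i) and Lemma \ref{step} to choose
$z_2\in Z^{(2)},\ldots,z_J\in Z^{(J)}$ successively. In view of
(\ref{start}) we arrive at
\begin{equation}\label{zJ}
M(z_J,d_J)^2\ll q^{o(1)}M^2\gamma(d_1)^{-1}
\prod_{j=1}^{J-1}\gamma(s_j)^{-1-j/J}.
\end{equation}
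There is a set $Y\subseteq Z$ with $R_J\le|Y|<2R_J$ which is $1$-spread
over $z_J$. Taking $s'=s_J$ in the definition we see that
$R_J\gg\gamma(s_J)$. The points counted by $\rho(z)$ for different
$z\in Y$ are distinct, because $c_2+\phi_2(\x_2)$ is coprime to $q$, and
they all lie in one coset of $\Lambda(z_J,d_J,1)$. Hence
$TR_J\ll M(z_J,d_J)$, by (\ref{cover}), and so
\[T^2R_J\ll M(z_J,d_J)^2\gamma(s_J)^{-1}.\]
Together with (\ref{Z}) and (\ref{zJ}) this gives
\[T^2|Z|\ll q^{o(1)}M^2\gamma(d_J)^{-1+1/J}\gamma(s_J)^{-1}
\ll q^{1/J+o(1)}M^2\gamma(q)^{-1}.\]
If the non-zero values of $\rho(z)$ are $\rho_1\ge\rho_2\ge\ldots$, we
have therefore bounded $i\rho_i^2$ by the right-hand side. Dividing by
$i$ and summing over $i\le q$ we obtain (\ref{genJ}). This establishes
(\ref{gen}) and (\ref{k1}).

It remains to prove (\ref{k2}), by a suitable choice of $\gamma$. For
$d\mid q$ let $h_d$ be the value of $h$ for the subgroup of $\Z^{2k}$ on
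which $d$ divides both $\phi_1$ and $\phi_2$, so that
$\exp h_d\asymp\cN(d)$. By (\ref{super}) we have
\begin{equation}\label{hd}
h_d+h_{d'}\le h_{\gcd(d,d')}+h_{{\rm lcm}(d,d')}.
\end{equation}
Consider all choices of $\gamma(p)\in[1,p]$, for $p\mid q$, such that
\[h_d+\log\gamma(d)\le h_1\qquad\mbox{for every }d\mid q.\]
These form a compact set containing $\gamma=1$, and we pick one with
$\gamma(q)$ maximal. Then $M\ll\cN(1)$. Call a divisor \emph{tight} if
equality holds for it. The divisor 1 is tight, and (\ref{hd}) shows that
the least common multiple of two tight divisors is tight. There is thus a
tight divisor $d$ which is a multiple of all the others. Since $q$ is
square-free, a prime $p\mid q/d$ divides no tight divisor, and the
maximality of $\gamma(q)$ forces $\gamma(p)=p$. Consequently
\[\gamma(q)=\frac qd\exp(h_1-h_d)\asymp\frac{q\,\cN(1)}{d\,\cN(d)},\]
and (\ref{k2}) follows from (\ref{gen}). The proof of Lemma \ref{key} is
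complete.

\section{Deduction of Theorem \ref{t1}}

We use Freiman's theorem in the form due to Green and Ruzsa \cite{GR}.
This says that a finite subset $A$ of an abelian group with
$|A+A|\le K|A|$ is contained in the sum of a finite subgroup and a
generalized arithmetic progression of rank $O_K(1)$, the sum having
$O_K(|A|)$ elements. Every subgroup of $\Z_q$ is itself a progression of
rank 1. We may therefore find $k=O_K(1)$, a box $\cC_1\subset\R^k$
centred at the origin, a linear form $\phi_1$ and an integer $c_1$, such
that $c_1+\phi_1(\cC_1\cap\Z^k)$ reduces modulo $q$ to a set of size
$O_K(|A|)$ containing $A$. From now on implied constants may depend on
$K$.

By (\ref{classes}) we have $N_1(1)/N_1(q)\ll|A|$ and
$N_1(1)/N_1(d)\gg|A_d|$, so that
\begin{equation}\label{NA}
N_1(d)\ll N_1(q)|A|/|A_d|,\qquad(d\mid q).
\end{equation}
Moreover each element of $A$ is congruent to $c_1+\phi_1(\x)$ for at
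least $N_1(q)$ integer points $\x\in2\cC_1$. We treat $B$ in the same
way, adding dummy variables if necessary so that $k$ is the same, and
apply Lemma \ref{key} to the bodies $2\cC_1$ and $2\cC_2$. Write
$L:=N_1(q)N_2(q)$. For units, the equation $ab=a'b'$ is equivalent to
$a/b'=a'/b$, and hence $E(A,B)\le L^{-2}\cE$. On the other hand
(\ref{cover}) and (\ref{NA}) give
\[\cN(d)\ll L\frac{|A||B|}{|A_d||B_d|}.\]
Cases (i) and (ii) of the theorem now follow from (\ref{k1}) and
(\ref{k2}) respectively.

To prove (\ref{double}) we keep the same notation for $A$. For each
$a\in A$ choose $\x_a\in\cC_1\cap\Z^k$ with
$c_1+\phi_1(\x_a)\equiv a\pmod q$, and let $X_0$ be the set of points
counted by $N_1(q)$. The sets $\x_a+X_0$ are disjoint and lie in
$2\cC_1$. Put
\[F(\xi):=\sum_{a\in A}\alpha_a\sum_{\x\in\x_a+X_0}e(-\xi\cdot\x),\]
and define $F'(\xi)$ similarly with the coefficients $\alpha'_a$. Then
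\[N_1(q)^2\sum_{a,b\in A}\alpha_a\alpha'_b\,\chi(a+b)
=\int_{[0,1]^k}F(\xi)F'(\xi)S(\xi)\,d\xi,\]
where
\[S(\xi):=\sum_{\x\in4\cC_1\cap\Z^k}\chi(2c_1+\phi_1(\x))e(\xi\cdot\x).\]
Since $|A|\ge q^{1/4+\ep}$, Theorem \ref{t2} applies to $S(\xi)$. With
(\ref{cover}) and (\ref{NA}) it shows that
$S(\xi)\ll_{\ep}N_1(q)|A|q^{-\delta}$, where $\delta=\ep^2/(150k)$. By
Cauchy's inequality and Parseval's identity the integral of $|FF'|$ is at
most $N_1(q)|A|$, and (\ref{double}) follows.

\end{document}
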